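\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\zt}{\tilde z}
\newcommand{\qt}{\tilde q}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calB}{\mathcal{B}}

\title{Smoothed Analysis of Local Max-Cut:\\
FLIP Stops in $\phi\, n^{O(\log\log\log n)}$ Steps on Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\bf We prove that, with high probability, the FLIP method for local max-cut
stops after $\phi\, n^{O(\log\log\log n)}$ flips, on every graph and under
every pivot rule. Here $n$ is the number of vertices and $\phi$ bounds the
densities of the random edge weights. The best previous bound for general
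graphs was $\phi\, n^{O(\sqrt{\log n})}$. The conjectured bound is polynomial
in $n$, and we do not reach it.}
\end{abstract}

\tableofcontents

\section{Introduction}

Local search is widely used and is usually fast, although for many problems
its worst-case running time is exponential. Spielman and Teng~\cite{ST}
explained a similar discrepancy for the simplex method. They let an adversary
choose the input, perturbed it at random, and bounded the running time on the
result. This approach is called smoothed analysis.

One of its main open problems concerns the simplest local search method for
the maximum cut problem. The method is believed to have polynomial smoothed
complexity on every graph, but the known bounds are quasi-polynomial. We
lower the exponent in these bounds from $O(\sqrt{\log n})$ to
$O(\log\log\log n)$.

\subsection{Local Max-Cut and the FLIP Method}

Let $G=(V,E)$ be a graph on $n$ vertices with edge weights $w_e$. A cut gives
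each vertex $v$ a \emph{state} $s_v\in\{-1,1\}$. Its weight is the total
weight of the edges whose ends have different states. To \emph{flip} $v$ is
to negate $s_v$. This increases the weight of the cut by the \emph{gain}
\begin{equation}\label{eqn:gain}
  s_v\sum_{u\sim v}w_{uv}s_u .
\end{equation}
The FLIP method starts from any cut and makes flips of positive gain until
there are none. A \emph{pivot rule} decides which of the available flips to
make. The same process describes asynchronous updates in Hopfield
networks~\cite{Hopfield} and better responses in party affiliation
games~\cite{FPT}.

Sch\"affer and Yannakakis~\cite{SY} proved that finding a locally maximal cut
is complete for the class PLS of~\cite{JPY}. Their proof yields instances on
which FLIP takes exponential time under every pivot rule.

\subsection{Smoothed Analysis of FLIP and Related Work}

In the standard smoothed model, an adversary chooses $G$ and, for each edge,
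a density on $[-1,1]$ that is at most $\phi$. The weights are drawn
independently from these densities. The adversary then sees the weights and
chooses the initial cut and all of the flips.

Polynomial bounds are known for special graphs. Els\"asser and
Tscheuschner~\cite{ET} treated graphs of logarithmic degree under Gaussian
perturbations. Angel, Bubeck, Peres and Wei~\cite{ABPW} treated complete
graphs and posed the problem of extending their theorem to all graphs. Their
bound was improved by Bibak, Carlson and Chandrasekaran~\cite{BCC}.
Schwartzman~\cite{Sch} obtained a polynomial bound for graphs of arboricity
$O(\log^{1-\delta}n)$, for fixed $\delta>0$, and the bound
$\phi\,n^{O(\log\log n)}$ for arboricity $O(\log n)$.

For general graphs, Etscheid and R\"oglin~\cite{ER} proved the bound
$\phi\,n^{O(\log n)}$. The work closest to ours is that of Chen, Guo,
Vlatakis-Gkaragkounis, Yannakakis and Zhang~\cite{CGVYZ}. They proved that
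$\phi\,n^{O(\sqrt{\log n})}$ flips suffice with high probability, and this is
the best published bound that we know. Both proofs find, inside any long
sequence of flips, a piece whose gains have large rank compared with its
length. They then take a union bound over such pieces.

Perturbation does not make every local search fast. Michel and
Scott~\cite{MS} showed that if three vertices may move at once, then
improving sequences of length $2^{\Omega(\sqrt n)}$ survive it.

\subsection{Our Results}

Our main result, Theorem~\ref{thm:main}, says that for every graph and every
$0<\eta<1/2$, with probability at least $1-\eta$, every sequence of improving
flips from every initial cut has length at most
\[
  \phi\,(n/\eta)^{O(\log\log\log n)} .
\]

The proof has two tools. Lemma~\ref{lem:packing} replaces the usual union
bound. It allows one linear equation to be counted many times, provided that
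its occurrences lie in separate parts of a hierarchy.
Theorem~\ref{thm:records} uses entropy to compress the flips that escape this
count.

\subsection{Intuition Through Entropy}

A very long run of FLIP contains about $2n$ consecutive flips whose gains are
all tiny. Each pair of successive flips of a vertex then gives a linear
equation in the weights. Say that these equations hold to $\lambda$ bits of
precision. A flip can be described in $O(\log n)$ bits. So, if the equations
were independent, a union bound would exclude the run once $\lambda$ was a
large multiple of $\log n$. The difficulty is that a vertex may satisfy the
same equation over and over.

We arrange time in a binary tree of blocks. Our first observation is that an
equation need only be independent of those inside its own block. This handles
vertices that flip at a steady rate, whatever the rate may be. It fails for a
vertex whose flips are separated by rapidly growing gaps, because a block
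that contains one of its later equations also contains the earlier ones.

For such a vertex $v$, consider a block in which $v$ flips several times in
the left half and once in the right half. The left half determines the value
of a weighted sum of the states that $v$ sees in the right half. Since the
weights are random, this sum acts as a hash of those states. If the states
were hard to describe, then either the two halves would share much
information or the right half would reveal much about the weights. The total
amount of such information is only $O(\log n)$ bits per flip. So the states
usually have short descriptions, which we store at the block.

Each remaining equation can now be read from the descriptions on a vertical
path in the tree. We have thus replaced the time axis, of length about $n$,
by the axis of heights, of length $h\approx\log n$. We apply the first
observation again to $O(\log\log h)$ hierarchies on this shorter axis. The
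number of hierarchies is the exponent in our bound.

The short descriptions depend on the weights, so we cannot test them against
the same randomness. Spielman and Teng met this obstacle in analyzing their
two-phase method, and overcame it by splitting the perturbation into two
independent parts. We follow them. One part is used to construct the
descriptions, and the other is used to test them.

\subsection{Discussion}

We do not prove that FLIP has polynomial smoothed complexity. Also, like the
main theorem of~\cite{CGVYZ}, ours holds with high probability. It does not
bound the expected number of flips.

Several ingredients come from earlier work. The pairing of successive flips
of a vertex is due to Etscheid and R\"oglin~\cite{ER}, as is the rank bound
used in Lemma~\ref{lem:hash}. Chen et al.~\cite{CGVYZ} certify the
independence of an equation by a neighbor that flips rarely, as we do in
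Lemma~\ref{lem:young}. The collision calculations in Lemmas~\ref{lem:round}
and~\ref{lem:hash} follow the leftover hash lemma~\cite{ILL}, and the minimum
over subsets in the latter is in the spirit of Slepian and Wolf~\cite{SW}.
The potential in Section~\ref{sec:records} is an entropy analog of
Hrushovski's predimension~\cite{Hr}.

\section{Notation and Mathematical Preliminaries}

We use the following notation throughout.
\begin{itemize}
\item $\lg$ is the base 2 logarithm, and $H$ is Shannon entropy in bits.
\item $n\ge32$ and $0<\eta<1/2$.
\item $N=2^h$ is the power of two with $2n\le N<4n$.
\item $L=\lceil\lg\lceil\lg(h+1)\rceil\rceil$. So $L\ge1$ and
  $L=O(\log\log\log n)$.
\item $\Lambda=\lg(n/\eta)$ and $\lambda=\lceil C_0L\Lambda\rceil$. The
  absolute constant $C_0\ge8$ is chosen in the proof of
  Theorem~\ref{thm:words}. The constants hidden by $O(\cdot)$ do not depend
  on $C_0$, except in Theorem~\ref{thm:main}.
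\item $q$ and $\qt$ are distinct primes between $2^\lambda$ and
  $2^{\lambda+2}$. They exist by Bertrand's postulate.
\item $z\in\mathbb F_q^E$ and $\zt\in\mathbb F_{\qt}^E$ are independent and
  uniformly distributed. The restriction of $z$ to $F\subseteq E$ is $z_F$.
\item $\delta=\eta/(8L+8)$.
\item A family of sets is \emph{laminar} if any two of its members are nested
  or disjoint.
\item A \emph{weighting} is a non-negative function whose values sum to at
  most 1.
\end{itemize}

\subsection{Entropy}

Besides the chain rule and the fact that conditioning does not increase
entropy, we need two standard consequences of Jensen's inequality. If $\nu_y$
is a weighting for each value $y$ of $Y$, then
\begin{equation}\label{eqn:code}
  H(X\mid Y)\le\Ex\lg\frac1{\nu_Y(X)} .
\end{equation}
If $X$ takes values in a finite set $\Omega$ and $W\ge0$, then
\begin{equation}\label{eqn:gibbs}
  \Ex\lg W(X)\le\lg\Big(\frac1{|\Omega|}\sum_{x\in\Omega}W(x)\Big)
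  +\lg|\Omega|-H(X).
\end{equation}

\begin{proposition}[Entropy of exposed coordinates]\label{pro:exposed}
Condition on an event of probability at least $\eta/2$. If a random variable
$Y$ determines a set of edges $K$ and the vector $z_K$, then
\[
  H(Y)\ge\Ex|K|\lg q-\lg(2/\eta).
\]
\end{proposition}
\begin{proof}
Each value of $Y$ fixes $|K|$ coordinates of $z$. So its conditional
probability is at most $(2/\eta)q^{-|K|}$.
\end{proof}

\subsection{Rounding the Weights}

The next lemma extracts $z$ and $\zt$ from the weights.

\begin{lemma}[Rounding]\label{lem:round}
Let the weights be independent with densities at most $\phi$. Let $Q\ge2$ be
an integer, and set $\epsilon=\eta^4/(9\phi Q^2n^8)$. There exist
$\alpha\in[0,1/\epsilon]$ and $\beta\in[0,1)$ for which the vector
$(\lfloor\alpha w_e+\beta\rfloor\bmod Q)_{e\in E}$ is within total variation
distance $\eta/4$ of uniform.
\end{lemma}
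\begin{proof}
Choose $\alpha$ and $\beta$ uniformly from their ranges. Let $w$ and $w'$ be
independent copies of one weight, and set $d=|w-w'|$. Given $\alpha$, $w$ and
$w'$, the two residues agree with probability
\[
  \max\big(0,\;1-\mathrm{dist}(\alpha d,Q\mathbb Z)\big).
\]
As a function of $\alpha d$, this has period $Q$ and integral 1 over a
period. So its average over $\alpha$ is at most $1/Q+\epsilon/d$. Moreover,
$d\le\sqrt{\epsilon/\phi}$ with probability at most $2\sqrt{\phi\epsilon}$.
Hence the residues agree with probability at most $1/Q+3\sqrt{\phi\epsilon}$.

By Cauchy--Schwarz, a distribution on $Q$ points with collision probability
$\chi$ is within $\frac12\sqrt{Q\chi-1}$ of uniform. By concavity, the
distance for one edge has expectation at most
$\frac12(3Q\sqrt{\phi\epsilon})^{1/2}=\eta/(2n^2)$. Sum over the edges, and
fix $\alpha$ and $\beta$ for which the sum is at most its expectation.
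\end{proof}

\subsection{Packing Equations in a Hierarchy}

Fix the following data, none of which may depend on $\zt$:
\begin{itemize}
\item a set $I$ of at most $N$ positions;
\item a laminar family of non-empty subsets of $I$, called \emph{parts}, that
  includes $I$ and the singletons;
\item for each $i\in I$, a finite set of \emph{symbols} and a weighting
  $\mu_i$ on it; and
\item a \emph{rule} that takes a part $P$, symbols $(\sigma_i)_{i\in P}$ and a
  number $t\in\{1,\dots,N\}$, and returns either nothing or an affine
  equation in the coordinates of $\zt$.
\end{itemize}

\begin{definition}[Packing]
A \emph{packing} for $(\sigma_i)_{i\in I}$ is a set of triples $(P,t,e)$, with
$e\in E$, such that for each triple
\begin{enumerate}
\item[(a)] the rule returns for $P$ and $t$ an equation that $\zt$ satisfies;
\item[(b)] $\zt_e$ has a non-zero coefficient in this equation; and
\item[(c)] $\zt_e$ has coefficient zero in the equation of every other triple
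  $(P',t',e')$ with $P'\subseteq P$.
\end{enumerate}
\end{definition}

Triples with disjoint parts may have the same equation.

\begin{lemma}[Packing]\label{lem:packing}
With probability at least $1-\delta$ over $\zt$, for all choices of the
symbols, every packing has size at most
\[
  \frac2\lambda\Big(\sum_{i\in I}\lg\frac1{\mu_i(\sigma_i)}+O(N\Lambda)\Big).
\]
\end{lemma}
\begin{proof}
Set $\theta=\qt/(4n^3)$ and $M=4N/\delta$. Note that $\lg\theta\ge\lambda/2$.
Let $\nu(P)$ be the number of parts contained in $P$, so $\nu(I)\le2N$.
Define
\[
  g_P=\sum\theta^{\,\text{size of the packing}}\prod_{i\in P}\mu_i(\sigma_i),
\]
where the sum is over all choices of symbols in $P$ and all packings whose
parts lie in $P$. Call $P$ \emph{good} if $g_P\le M^{\nu(P)}$. The
\emph{children} of $P$ are the maximal parts properly contained in it. We will
show that
\begin{equation}\label{eqn:packing}
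  \Ex\big[g_P\cdot\mathbf 1\{\text{all children of $P$ are good}\}\big]
  \le2M^{\nu(P)-1}.
\end{equation}

Fix the set $\Theta$ of pairs $(t,e)$ that the packing attaches to $P$
itself, and let $F$ be the set of their edges. By (b) and (c), these edges
are distinct, and none of them occurs in an equation attached to a smaller
part. For a child $P'$, let $g_{P'}^F$ be the sum of those terms of $g_{P'}$
in which no equation involves $F$. This sum does not depend on $\zt_F$, and
$g^F_{P'}\le g_{P'}$.

Condition on the coordinates of $\zt$ outside $F$. If some $g^F_{P'}$ exceeds
$M^{\nu(P')}$, then $P'$ is not good and $\Theta$ contributes nothing.
Otherwise, the product of the sums $g^F_{P'}$ is at most $M^{\nu(P)-1}$. When
$P=\{i\}$, this product is replaced by $\sum_\sigma\mu_i(\sigma)\le1$.

Now choose one term from each of these sums. If (b) and (c) hold, then each
equation attached to $P$ involves exactly one coordinate of $\zt_F$, and these
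coordinates are distinct. So all of these equations hold with probability
$\qt^{-|\Theta|}$. Thus $\Theta$ contributes at most
$(4n^3)^{-|\Theta|}M^{\nu(P)-1}$ to the left side of~\eqref{eqn:packing}.
There are at most $(2n^3)^k$ sets $\Theta$ of size $k$, and
\eqref{eqn:packing} follows.

By Markov's inequality, the probability that $P$ is not good while its
children are good is at most $2/M$. So all parts are good with probability at
least $1-4N/M=1-\delta$. In this case each term of $g_I$ is at most $M^{2N}$.
Take logarithms, and note that $\lg M=O(\Lambda)$.
\end{proof}

\section{Sequences of Flips}

In this section we encode sequences of flips as words and sort their
equations into types. We then show that the equations of one type are rare.

\subsection{Words and Arcs}

A \emph{word} is a sequence of $N$ letters
\[
  (v_t,\xi_t,r_t)\in V\times\{-1,1\}\times\{-n,\dots,n\},
\]
in which successive letters of the same vertex have opposite signs $\xi$.
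Letter $t$ represents a flip of $v_t$ at time $t$ into the state $\xi_t$. We
call $r_t$ its \emph{residual}. We write $s_u(t)$ for the state of $u$ after
time $t$. For a vertex that does not appear in the word, we set $s_u(t)=1$.
If $u$ flips in an interval of time, then the letters in that interval
determine the state of $u$ throughout it.

An \emph{arc} of $v$ is a pair $(t',t)$ of times of successive flips of $v$.
A neighbor $u$ of $v$ is \emph{changed} in this arc if $s_u(t)\ne s_u(t')$.
The \emph{support} of the arc is the set of edges from $v$ to its changed
neighbors. The \emph{equation} of the arc is
\begin{equation}\label{eqn:arc}
  \sum_{u\sim v}\big(s_u(t)-s_u(t')\big)z_{uv}=r_t-r_{t'} .
\end{equation}
Its coefficients are $\pm2$ on the support and $0$ elsewhere.

\begin{definition}[Valid word]
A word is \emph{valid} if every arc has non-empty support, and the equation of
every arc holds both for $z$ in $\mathbb F_q$ and for $\zt$ in
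$\mathbb F_{\qt}$.
\end{definition}

Reversing the order of the letters and negating the signs $\xi$ multiplies
each equation by $-1$. So the reversal of a valid word is valid.

\subsection{Steps and Forks}

The \emph{blocks} of height $j$ are the intervals obtained by cutting
$\{1,\dots,N\}$ into pieces of length $2^j$. A block of positive height has a
left half and a right half. An arc is \emph{at} the smallest block that
contains both of its ends. A vertex has an arc at $x$ exactly when it flips in
both halves of $x$, and it then has only one. A vertex is \emph{repeated} in a
block if it flips there at least twice.

\begin{definition}[Steps and forks]
Let $(t',t)$ be an arc of $v$ at $x$.
\begin{itemize}
\item It is a \emph{fork} if $v$ is repeated in both halves of $x$.
\item It is a \emph{step} if $t$ is the only flip of $v$ in the right half of
  $x$.
\item A step is \emph{old} if the flip $t''$ of $v$ that precedes $t'$ exists
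  and lies in $x$, and every changed neighbor flips at least twice in $x$
  before $t''$. All other steps are \emph{young}.
\end{itemize}
\end{definition}

\begin{proposition}[Counting steps and forks]\label{pro:count}
Every word, or else its reversal, has at least $N/4$ steps. Every word has at
most as many forks as young steps.
\end{proposition}
\begin{proof}
If a vertex flips at least twice, then its flips and the blocks of its arcs
form a binary tree in which the flips are the leaves. These trees have at
least $N-n\ge N/2$ leaves in all. The leaves that are right children
correspond to the steps of the word. Those that are left children correspond
to the steps of its reversal.

In a binary tree, the internal nodes with no leaf child are fewer than those
with two leaf children. The former are forks, and the latter are young steps.
\end{proof}

\begin{proposition}[Predecessor of an old step]\label{pro:pred}
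If $(t',t)$ is an old step of $v$ at $x$, then the preceding arc $(t'',t')$ of
$v$ is a step, and its block lies in the left half of $x$.
\end{proposition}
\begin{proof}
Both $t''$ and $t'$ lie in the left half of $x$, and $t'$ is the last flip of
$v$ in that half.
\end{proof}

\subsection{Young Steps are Rare}

\begin{lemma}[Few young steps]\label{lem:young}
With probability at least $1-\delta$, every valid word has
$O(N\Lambda/\lambda)$ young steps.
\end{lemma}
\begin{proof}
Let $(t',t)$ be a young step of $v$ at $x$. We first find an edge $uv$ in its
support that lies in the support of at most five other arcs contained in $x$.
Any such arc belongs to $u$ or to $v$.

If $v$ flips only twice in $x$, let $u$ be any changed neighbor. The only
other candidates are the at most two arcs of $u$ that contain $t'$ or $t$.

Otherwise, let $u$ be a changed neighbor that flips at most once in $x$ before
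$t''$. The other candidates are
\begin{itemize}
\item at most one arc of $v$ that ends by time $t''$;
\item the arc $(t'',t')$;
\item at most one arc of $u$ that begins before $t''$; and
\item at most two arcs of $u$ that contain $t'$ or $t$.
\end{itemize}

Mark each young step independently with probability $1/6$. Retain a marked
step if none of its at most five competitors is marked. As
$\frac16(\frac56)^5>\frac1{15}$, some outcome retains at least a fifteenth of
the young steps.

We apply Lemma~\ref{lem:packing}. The positions are the times, the parts are
the blocks, and the symbols are the letters, weighted uniformly. The rule
returns the equation of the arc ending at $t$ whenever this arc is contained
in the given block. The retained steps, with their blocks and chosen edges,
form a packing. Each letter has $\lg(1/\mu_i)=O(\lg n)$, and the lemma
follows.
\end{proof}

\section{Short Records for Old Steps}\label{sec:records}
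\setcounter{theorem}{0}

In this section we attach a record to each block of positive height. We show
that, given $z$, the records have short descriptions.

\begin{definition}[Summaries, patterns and records]
The \emph{summary} $J_x$ of a block $x$ lists, for each vertex $u$ that has an
arc at $x$,
\begin{itemize}
\item the name of $u$, and the two times and two residuals of the arc;
\item the states of $u$ at the start, the middle and the end of $x$; and
\item whether the arc is a fork, and whether it is an old step.
\end{itemize}
The \emph{pattern} of an old step $(t',t)$ of $v$ at $x$ is the vector $p_v$
of the states $s_u(t)$ of those neighbors $u$ of $v$ that have an arc at $x$.
Suppose that some of the old steps have been designated as \emph{kept}. The
\emph{record} $\sigma_x$ consists of $J_x$, the set of kept steps at $x$, and
their patterns.
\end{definition}

There is a weighting $\rho$ on summaries such that
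$\lg(1/\rho(J))=O((1+a)\lg n)$ whenever $J$ lists $a$ arcs. A word has fewer
than $N$ arcs, so every word satisfies
\begin{equation}\label{eqn:summaries}
  \sum_x\lg\frac1{\rho(J_x)}=O(N\lg n).
\end{equation}
A single pattern, on the other hand, may have nearly $n$ entries.

\begin{theorem}[Short records]\label{thm:records}
Let $\calE$ be an event of probability greater than $\eta/2$, and let $X$ be a
function of $(z,\zt)$ that is a valid word on $\calE$. There are weightings
$\mu^z_x$ on records, which depend on the outcome only through $z$, and a
choice of kept steps for each outcome in $\calE$, with the following property.
With probability greater than $\eta/4$, the event $\calE$ holds,
\[
  \sum_x\lg\frac1{\mu_x^z(\sigma_x)}=O(N\Lambda),
\]
and only $O(N\Lambda/\lambda)$ old steps of $X$ are not kept.
\end{theorem}

All probabilities, expectations and entropies in the rest of this section are
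conditioned on $\calE$. We write $\kappa=\lg(2/\eta)$. For a block $y$, let
$X_y$ be the letters of $X$ in $y$. Let $U_y$ be the set of edges both of
whose ends are repeated in $y$. Our potential is
\[
  \Phi(y)=H(X_y,z_{U_y})-\Ex|U_y|\lg q .
\]

For a block $x$ of positive height, we define
\begin{itemize}
\item $Z$, the set of vertices that have an arc at $x$;
\item $S\subseteq Z$, the set of vertices whose arc at $x$ is an old step;
\item $F$, the set of edges with one end in $S$ and the other in $Z$;
\item $K$, the set of edges both of whose ends have forks at $x$;
\item $Y=(J_x,z_K)$ and $p=(p_v)_{v\in S}$; and
\item $c=(c_v)_{v\in S}$, where $c_v=\sum_up_v(u)z_{uv}$.
\end{itemize}
The summary $J_x$ determines $Z$, $S$, $F$ and $K$. Let $\mu$ be the
conditional law of $p$ given $Y$. For $T\subseteq S$, let $\mu(\pi_T)$ be the
conditional probability that $p_v=\pi_v$ for all $v\in T$. For $\pi$ in the
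support of $\mu$, set
\begin{equation}\label{eqn:Gamma}
  \Gamma_x(\pi)=\min_{T\subseteq S}
  \Big(\lg\frac1{\mu(\pi_T)}+\frac{|S\setminus T|}2\lg q\Big).
\end{equation}
This is the cost of describing some of the patterns and paying a fixed penalty
for each of the others.

\begin{proof}[Proof of Theorem~\ref{thm:records}]
In Lemma~\ref{lem:merge} we prove that if $x$ has halves $A$ and $B$, then
\[
  \Phi(x)\le\Phi(A)+\Phi(B)+2H(J_x)+\kappa+\tfrac12\Ex|S|
  -\tfrac12\Ex\Gamma_x(p).
\]
We sum this inequality over all $x$. A block of height zero has
$\Phi=O(\lg n)$. The block of height $h$ has $\Phi\ge-\kappa$, by
Proposition~\ref{pro:exposed}. The sizes of the sets $S$ sum to at most $N$,
and $\sum_xH(J_x)=O(N\lg n)$ by \eqref{eqn:code} and \eqref{eqn:summaries}.
Therefore
\[
  \Ex\sum_x\Gamma_x(p)=O(N\Lambda).
\]
As $\Gamma_x\ge0$, Markov's inequality gives
$\sum_x\Gamma_x(p)=O(N\Lambda)$ with conditional probability at least $1/2$.

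At each block, we keep the steps of the vertices in a set $T$ that attains the
minimum defining $\Gamma_x(p)$. At most $2\Gamma_x(p)/\lambda$ old steps at
$x$ are not kept. We define
\[
  \mu_x^z(J,T,\pi_T)=\rho(J)\,2^{-|S|}\,
  \Pr\big[p_T=\pi_T\bigm|Y=(J,z_K)\big],
\]
where $S$ and $K$ are read from $J$. We take the value to be zero if the
condition has probability zero. This is a weighting, and it depends on the
outcome only through $z$. Finally,
\[
  \lg\frac1{\mu^z_x(\sigma_x)}\le\lg\frac1{\rho(J_x)}+|S|+\Gamma_x(p),
\]
and the theorem follows from~\eqref{eqn:summaries}.
\end{proof}

\subsection{Merging Two Halves}

\begin{lemma}[Merging]\label{lem:merge}
If $x$ has left half $A$ and right half $B$, then
\[
  \Phi(x)\le\Phi(A)+\Phi(B)+2H(J_x)+\kappa+\tfrac12\Ex|S|
  -\tfrac12\Ex\Gamma_x(p).
\]
\end{lemma}
\begin{proof}
We have $U_A\cap U_B=K$ and $U_A\cup U_B\cup F\subseteq U_x$. A vertex of $S$
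flips only once in $B$, so $F$ is disjoint from $U_B$, and hence from $K$.
Define
\[
  \mathsf A=(J_x,X_A,z_{U_A\cup F}),\qquad
  \mathsf B=(J_x,X_B,z_{U_B}),\qquad
  \mathsf C=(Y,z_F,c).
\]
Every vertex of $Z$ flips in $B$, so $\mathsf B$ determines $(Y,p)$. By
Lemma~\ref{lem:left} below, $\mathsf A$ determines $\mathsf C$. Therefore
\begin{align*}
  H(\mathsf A,\mathsf B)
  &\le H(\mathsf A)+H(\mathsf B\mid\mathsf C)\\
  &\le H(\mathsf A)+H(p\mid\mathsf C)+H(\mathsf B\mid Y,p)\\
  &=H(\mathsf A)+H(\mathsf B)-H(Y)-H(p\mid Y)+H(p\mid\mathsf C).
\end{align*}
Each further coordinate of $z$ adds at most $\lg q$ to the entropy, so
\begin{align*}
  H(X_x,z_{U_x})&\le H(\mathsf A,\mathsf B)
     +\Ex|U_x\setminus(U_A\cup U_B\cup F)|\lg q,\\
  H(\mathsf A)&\le H(J_x)+H(X_A,z_{U_A})+\Ex|F\setminus U_A|\lg q,\\
  H(\mathsf B)&\le H(J_x)+H(X_B,z_{U_B}).
\end{align*}
We also have $|U_A\cup U_B\cup F|=|U_A|+|U_B|-|K|+|F\setminus U_A|$.
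Setting $d=H(Y)-\Ex|K|\lg q+\kappa$ and combining these relations, we obtain
\begin{equation}\label{eqn:merge}
  \Phi(x)\le\Phi(A)+\Phi(B)+2H(J_x)+\kappa-d-H(p\mid Y)+H(p\mid\mathsf C).
\end{equation}

Applying Proposition~\ref{pro:exposed} to $Y$ gives $d\ge0$. Applying it to
$(Y,z_F)$ gives $\Ex|F|\lg q-H(z_F\mid Y)\le d$. So Lemma~\ref{lem:hash} below
implies
\[
  H(p\mid\mathsf C)-H(p\mid Y)
  \le-\tfrac12\Ex\Gamma_x(p)+\tfrac12\Ex|S|+\tfrac12d .
\]
Substitute this into~\eqref{eqn:merge} and drop the term $-d/2$.
\end{proof}

\begin{lemma}[The left half knows the values]\label{lem:left}
The triple $(J_x,X_A,z_{U_A\cup F})$ determines $c$.
\end{lemma}
\begin{proof}
Let $(t',t)$ be the old step of $v\in S$. We rearrange its
equation~\eqref{eqn:arc} as
\[
  c_v=r_t-r_{t'}+\sum_{u\sim v,\;u\in Z}s_u(t')z_{uv}
  -\sum_{u\sim v,\;u\notin Z}\big(s_u(t)-s_u(t')\big)z_{uv}.
\]
The residuals are listed in $J_x$. In the first sum, the edges lie in $F$ and
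the states are determined by $X_A$.

Now consider a neighbor $u\notin Z$. If $u$ does not flip in $A$, then it is
not changed, because the step is old. If $u$ does flip in $A$, then it does
not flip in $B$, so $X_A$ determines its coefficient. When this coefficient is
non-zero, both $u$ and $v$ are repeated in $A$, again because the step is old.
So $uv\in U_A$.
\end{proof}

\subsection{The Weights as a Hash Function}

The following lemma makes no assumption about how $p$ and $z_F$ are
correlated.

\begin{lemma}[Hashing]\label{lem:hash}
\[
  H(p\mid Y,z_F,c)\le H(p\mid Y)-\tfrac12\Ex\Gamma_x(p)
  +\tfrac12\Big(\Ex|S|+\Ex|F|\lg q-H(z_F\mid Y)\Big).
\]
\end{lemma}
\begin{proof}
We fix the value of $Y$ and average over it at the end. Give each $\pi$ in the
support of $\mu$ the mass $\omega(\pi)=\mu(\pi)2^{\Gamma_x(\pi)/2}$. Its
\emph{values} are the sums $\sum_u\pi_v(u)z_{uv}$ for $v\in S$. For a given
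$z_F$, let $m(c')$ be the total mass of those $\pi$ whose values are $c'$, and
let $W(z_F)=\sum_{c'}m(c')^2$.

We apply~\eqref{eqn:code} with the weighting $\omega(\pi)/m(c)$ on the $\pi$
whose values are $c$. As $m(c)\le\sqrt{W(z_F)}$, we find
\[
  H(p\mid z_F,c)\le H(p)-\tfrac12\Ex\Gamma_x(p)+\tfrac12\Ex\lg W(z_F).
\]
By~\eqref{eqn:gibbs}, it remains to show that the average $\overline W$ of $W$
over all of $\mathbb F_q^F$ is at most $2^{|S|}$.

Given $\pi$ and $\pi'$, let $T$ be the set of $v$ for which $\pi_v=\pi'_v$.
The two have the same values exactly when $z_F$ satisfies $|S\setminus T|$
linear equations. Each of these is non-zero, as $q$ is odd, and each variable
occurs in at most two of them. A basis of the columns of this system must have
a non-zero entry in every row, so the rank is at least $|S\setminus T|/2$.
Thus the values agree for at most a $q^{-|S\setminus T|/2}$ fraction of the
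vectors $z_F$.

Using the inequality
$2^{\Gamma_x(\pi)/2}\,2^{\Gamma_x(\pi')/2}
\le\frac12\big(2^{\Gamma_x(\pi)}+2^{\Gamma_x(\pi')}\big)$
and the symmetry between $\pi$ and $\pi'$, we obtain
\[
  \overline W\le\sum_\pi\mu(\pi)\sum_{T\subseteq S}
  2^{\Gamma_x(\pi)}\mu(\pi_T)\,q^{-|S\setminus T|/2}.
\]
By~\eqref{eqn:Gamma}, each term of the inner sum is at most 1.
\end{proof}

\section{Smoothed Analysis of FLIP}
\setcounter{theorem}{0}

\begin{theorem}[Main]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a
graph on $n\ge32$ vertices whose edge weights are independent and have
densities on $[-1,1]$ that are at most $\phi$. Let $0<\eta<1/2$. With
probability at least $1-\eta$, every sequence of flips of positive gain, from
every initial cut, has length at most
\[
  \phi\,(n/\eta)^{C\lg\lg\lg n}.
\]
\end{theorem}

We derive this from the following statement about the uniform vectors $z$ and
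$\zt$.

\begin{theorem}[No valid words]\label{thm:words}
If $C_0$ is sufficiently large, then a valid word exists with probability at
most $\eta/2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:round} with $Q=q\qt$, and set
$\hat w_e=\lfloor\alpha w_e+\beta\rfloor$. By the Chinese remainder theorem,
the pair $(\hat w\bmod q,\ \hat w\bmod\qt)$ is within total variation distance
$\eta/4$ of $(z,\zt)$. So, with probability at least $1-\eta$, no word is
valid for this pair.

Suppose that $N$ consecutive flips all have gains in $(0,\epsilon]$. We form a
word from them by setting
\[
  r_t=\sum_{u\sim v_t}s_u\,\hat w_{uv_t},
\]
where $s$ is the cut at time $t$. As $|\hat w_e-\alpha w_e|\le1$, formula
\eqref{eqn:gain} gives $|r_t|\le\alpha\epsilon+(n-1)\le n$. The equation of
every arc holds for $\hat w$ over the integers. If an arc had no changed
neighbor, then its two flips would have opposite gains, which could not both
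be positive. So the word is valid.

Thus, with probability at least $1-\eta$, every $N$ consecutive improving
flips gain more than $\epsilon$. The total gain is at most
$\sum_e|w_e|\le n^2$, so there are at most $N(n^2/\epsilon+1)$ flips. Finally,
$\phi\ge1/2$ and $1/\epsilon=9\phi Q^2n^8/\eta^4=\phi\,(n/\eta)^{O(L)}$.
\end{proof}

The restriction of the weights to $[-1,1]$ was needed only to bound the total
gain. So the theorem also holds, with $1/\sigma$ in place of $\phi$, for
Gaussian perturbations of standard deviation $\sigma\le1$ of arbitrary weights
in $[-1,1]$. In that case we bound $\sum_e|w_e|$ by Markov's inequality.

To prove Theorem~\ref{thm:words}, we group the kept steps into chains.

\begin{definition}[Links and chains]
Let $(t_0,t_1)$ and $(t_1,t_2)$ be kept steps of $v$, at $x'$ and $x$
respectively. By Proposition~\ref{pro:pred}, $x'$ lies in the left half of
$x$. The \emph{path} of the pair is the set of blocks $y$ with
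$x'\subseteq y\subseteq x$. The pair is a \emph{link} if $v$ has no fork on
this path. The \emph{equation of the link} is the equation of $(t_1,t_2)$. A
\emph{chain} is a maximal sequence of kept steps in which every two
consecutive steps form a link.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:words}]
Let $\calE$ be the event that a valid word exists, and suppose that its
probability exceeds $\eta/2$. By Proposition~\ref{pro:count}, we may choose on
$\calE$ a valid word $X$ with at least $N/4$ steps. We apply
Theorem~\ref{thm:records} to $X$.

Lemma~\ref{lem:bands} below provides laminar families
$\calB_0,\dots,\calB_{2L}$ of intervals, which we call \emph{bands}. For each
family we set up Lemma~\ref{lem:packing} as follows.
\begin{itemize}
\item The positions are the blocks of positive height.
\item Each band $[a,b]\subseteq[1,h]$ of the family and each block $y$ of
  height $b$ define a part. It consists of the blocks in $y$ whose heights lie
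  in $[a,b]$. Together with the singletons and the whole set, these parts form
  a laminar family.
\item The symbols are the records, weighted by $\mu_x^z$.
\item The rule returns the equation of the link ending at time $t$ whenever
  the part contains its path. Lemma~\ref{lem:read} shows that this equation
  can be computed from the records in the part.
\end{itemize}
For each value of $z$, these data are fixed and $\zt$ is still uniform. So the
probability that one of these $2L+1$ applications fails, or that the
conclusion of Lemma~\ref{lem:young} fails, is at most $(2L+2)\delta=\eta/4$.

Hence there is an outcome in which none of them fails and the conclusions of
Theorem~\ref{thm:records} hold. Fix such an outcome. Then each of the
following is $O(N\Lambda/\lambda)$:
\begin{itemize}
\item the number of young steps, and therefore the number of forks;
\item the number of old steps that are not kept; and
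\item the size of any packing for the records of $X$, in any of the families.
\end{itemize}

We next count the chains. By Proposition~\ref{pro:pred}, the first step
$(t_1,t_2)$ of a chain is preceded by a step $(t_0,t_1)$. Either that step is
not kept, or there is a fork of the same vertex on the path between the two. A
step precedes at most one step. A fork at $y$ is responsible for at most one
chain, since $t_1$ must be the last flip of its vertex in $y$. So there are
$O(N\Lambda/\lambda)$ chains.

Consider a chain whose blocks have heights $\gamma_0<\dots<\gamma_R$.
Lemma~\ref{lem:bands} selects $m_j$ bands from $\calB_j$ for this chain, where
\[
  R+1\le(2L+2)+2Lm_0+\sum_{j=1}^{2L}m_j .
\]
By Lemma~\ref{lem:pack}, for each $j$ the sum of $m_j$ over all chains is at
most four times the size of a packing. Summing over the chains, we find that
there are $O(LN\Lambda/\lambda)$ kept steps. Therefore
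\[
  N/4\le\text{number of steps}=O(LN\Lambda/\lambda)=O(N/C_0),
\]
which is false when $C_0$ is sufficiently large.
\end{proof}

\subsection{Reading a Link from its Path}

\begin{lemma}[Reading a link]\label{lem:read}
The equation of a link is determined by the time $t_2$ and the records of the
blocks on its path.
\end{lemma}
\begin{proof}
The summaries identify $v$, $t_1$, $x$, $x'$ and the two residuals. It remains
to find $s_u(t_2)-s_u(t_1)$ for each neighbor $u$ of $v$. Let $\tau$ be the
middle of $x'$, so that $t_0<\tau<t_1$. An arc that crosses $\tau$ is at a
block containing $x'$.

Suppose first that $u$ has no arc at a block of the path. We claim that the
difference is zero. Otherwise, $u$ flips between $t_1$ and $t_2$. As
$(t_1,t_2)$ is old, $u$ also flips in $x$ before $t_0$. So an arc of $u$ inside
$x$ crosses $\tau$, and this arc is at a block of the path, a contradiction.

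Now suppose that $u$ has an arc on the path. We find the two states
separately.

\emph{The state $s_u(t_2)$.} If $u$ has an arc at $x$, this state appears in
the pattern of $(t_1,t_2)$. If not, let $y$ be the highest block of the path at
which $u$ has an arc. Every flip of $u$ in $x$ lies in $y$, since otherwise
$u$ would have an arc at a higher block of the path. As $y$ lies in the left
half of $x$, the state $s_u(t_2)$ equals the state at the end of $y$. This is
listed in $J_y$.

\emph{The state $s_u(t_1)$.} If $u$ has an arc at $x'$, this state appears in
the pattern of $(t_0,t_1)$. If not, then $u$ is absent from one half of $x'$,
and we claim that $s_u(t_1)$ equals the state of $u$ at $\tau$. This is clear
if $u$ is absent from the right half. If $u$ is absent from the left half, then
it is not changed in the old step $(t_0,t_1)$. So $s_u(t_1)=s_u(t_0)$, which is
again the state at $\tau$.

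To find the state at $\tau$, let $y$ be the lowest block of the path at which
$u$ has an arc, and let $y_0$ be the half of $y$ that contains $x'$. No arc of
$u$ inside $y_0$ crosses $\tau$. So all flips of $u$ in $y_0$ lie on one side
of $\tau$. The arc of $u$ at $y$ has one end in $y_0$, and the time of this end
reveals the side. The state at $\tau$ is accordingly the state at the start or
at the end of $y_0$. Both are listed in $J_y$.
\end{proof}

\subsection{Choosing the Bands}

A \emph{dyadic interval} of length $2^i$ is a set
$\{k2^i,\dots,(k+1)2^i-1\}$ with $k\ge0$.

\begin{lemma}[Bands]\label{lem:bands}
There are laminar families $\calB_0,\dots,\calB_{2L}$ of intervals of integers
with the following property. Given integers
$1\le\gamma_0<\dots<\gamma_R\le h$, one can select, for each $j$, some number
$m_j$ of pairwise disjoint members of $\calB_j$ so that
\begin{enumerate}
\item[(a)] each selected band lies in $[\gamma_0,\gamma_R]$ and contains two
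  consecutive $\gamma$'s; and
\item[(b)] $R\le1+2L(m_0+1)+\sum_{j\ge1}m_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\calB_0$ be the family of dyadic intervals. For each
$\Delta\in\{2,4,\dots,2^L\}$, form the family of intervals
\[
  [\min D',\ \max D],
\]
where $D'\subset D$ are dyadic intervals of lengths $2^{k\Delta}$ and
$2^{(k+1)\Delta}$ for some $k\ge0$. This family is laminar. Indeed, members
with the same $D$ are nested, and members with the same $k$ but different $D$
are disjoint. A member with larger $k$ is a union of dyadic intervals at least
as long as $D$. The other $L$ families are the mirror images of these, and
consist of the intervals $[\min D,\ \max D']$.

For $1\le r\le R$, let $2^{i_r}$ be the length of the smallest dyadic interval
that contains $\gamma_{r-1}$ and $\gamma_r$. Then $1\le i_r\le2^L$. Also
$i_r\ne i_{r+1}$, since $\gamma_r$ cannot lie in both halves of one interval.

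Call $r$ a \emph{valley} if $1<r<R$ and $i_r<\min(i_{r-1},i_{r+1})$. For each
valley, select from $\calB_0$ the smallest dyadic interval containing
$\gamma_{r-1}$ and $\gamma_r$. It contains no other $\gamma$. So these
intervals are disjoint and satisfy (a). The sequence $i_1,\dots,i_R$ then has
at most $m_0+1$ maximal increasing stretches and at most $m_0+1$ maximal
decreasing stretches.

Consider a maximal increasing stretch $i_f<\dots<i_g$. For $f<r\le g$, let the
\emph{cell} of $r$ be the smallest set of the form
$\{k\Delta+1,\dots,(k+1)\Delta\}$, with $\Delta$ a power of two, that contains
$i_{r-1}$ and $i_r$. Then $2\le\Delta\le2^L$. Different indices $r$ have
different cells, because an increasing sequence crosses the middle of a cell
only once. Discard those $r$ whose cell contains $i_g$. There are at most $L$
of them, one for each $\Delta$.

For each remaining $r$, let $D'$ and $D$ be the dyadic intervals of lengths
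$2^{k\Delta}$ and $2^{(k+1)\Delta}$ that contain $\gamma_{r-1}$. Select the
band $[\min D',\max D]$ from the family for $\Delta$. We have
\begin{itemize}
\item $\gamma_r\in D$, as $i_r\le(k+1)\Delta$;
\item $\gamma_g\notin D$, as $i_g>(k+1)\Delta$; and
\item $\gamma_{r-2}\notin D'$, as $i_{r-1}>k\Delta$.
\end{itemize}
So the band contains $\gamma_{r-1}$ and $\gamma_r$, and it lies strictly
between $\gamma_{f-1}$ and $\gamma_g$. In particular, bands from different
increasing stretches are disjoint.

Suppose that $r<r'$ lie in the same stretch and have the same $\Delta$. Then
the cell of $r'$ is above that of $r$. So the interval $D$ for $r$ is no longer
than the interval $D'$ for $r'$. The former contains $\gamma_{r-1}$, which lies
to the left of the latter. Both are dyadic, so the former lies entirely to the
left of the latter, and the two bands are disjoint.

We treat the decreasing stretches symmetrically, using the mirror families.
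Each of the $R-1$ pairs $(i_{r-1},i_r)$ has now either produced a band or been
discarded. At most $2L(m_0+1)$ were discarded, which proves (b).
\end{proof}

\begin{lemma}[From bands to packings]\label{lem:pack}
Fix $j$, and apply Lemma~\ref{lem:bands} to the heights of the blocks of each
chain. There is a packing, for the parts defined by $\calB_j$, whose size is at
least a quarter of the sum of $m_j$ over all chains.
\end{lemma}
\begin{proof}
Consider a chain of $v$ with blocks $x_0\subset\dots\subset x_R$, and a band
$[a,b]$ selected for it. Choose a link of the chain whose two heights lie in
the band. Let $P$ be the part defined by the band and the block of height $b$
that contains $x_0$. Then $P$ contains the path of the link. Every block of $P$
lies in $x_R$ and is at least as high as $x_0$.

We claim that no other band selected from $\calB_j$ for a chain of $v$ yields a
part $P'\subseteq P$. Suppose that one did, and let $x^*\in P'$ be the upper
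block of its link. If $x^*$ did not contain $x_0$, the two would be disjoint.
As $v$ is repeated in both, it would have a fork at the smallest block
containing both. This block lies between $x_0$ and $x_R$, which the definition
of a link forbids. So $x_0\subseteq x^*\subseteq x_R$.

Let $k$ be the largest index with $x_k\subseteq x^*$. If $x^*\ne x_k$, then
$x^*$ lies in the left half of $x_{k+1}$. The last flip of $v$ in $x^*$ would
then end both the step at $x_k$ and the step at $x^*$, which is impossible. So
$x^*=x_k$, and the two bands were selected for the same chain. But then they
are disjoint, contradicting $P'\subseteq P$.

For each chosen link, pick an edge $uv$ in the support of its equation, where
$v$ is the vertex of the link. Color the vertices red and blue independently
and uniformly, and retain the link if $v$ is red and $u$ is blue. Some coloring
retains at least a quarter of the chosen links.

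The triples $(P,t_2,uv)$ of the retained links form a packing. Indeed, the
edge $uv$ can occur only in equations of $u$ and $v$. No link of $u$ is
retained, and by the claim no other retained link of $v$ has its part inside
$P$.
\end{proof}

\section{Discussion and Open Questions}

\subsection{Removing the last factor}

Whether FLIP has polynomial smoothed complexity on all graphs remains open.
Our only super-constant loss in the exponent comes from
Lemma~\ref{lem:bands}. Each of its $2L+1$ families is charged for all of the
records. A polynomial bound would follow if the families could share this cost.

It is natural to try to compress the records a second time, along the axis of
heights. The obstacle we met is that a part reaching above a fork may contain
many chains of one vertex, while Lemma~\ref{lem:hash} uses the edges of that
vertex to hash only one pattern.

\subsection{Expected running time}

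Our bound has the factor $(1/\eta)^{O(\log\log\log n)}$, which is too large to
integrate over $\eta$. We do not know whether the expected length of the
longest improving sequence is also $\phi\,n^{O(\log\log\log n)}$.

\subsection{Other local search problems}

Lemma~\ref{lem:packing} applies to any family of linear equations.
Theorem~\ref{thm:records} also uses the facts that each move changes one
vertex and that each weight is shared by only two vertices. It would be
interesting to extend it to cuts with more than two sides and to coordination
games with many strategies.

\end{document}
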